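\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\newcommand{\A}{\mathcal{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\sH}{\sigma_{\rm H}}
\newcommand{\up}{\uparrow}
\newcommand{\dn}{\downarrow}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ch}{Ch}
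\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dv}{div}

\title{The fractional quantum Hall effect in the Hubbard model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every rational number is the Hall conductance of a stable gapped phase of the
repulsive Hubbard model on the square lattice, with periodic nearest-neighbour hopping, a periodic
potential and a uniform Zeeman field. We start from a free insulator, whose conductance is the
index of its $K$-theory class, and divide this index by coupling to a finite gauge field. We show
that the resulting gap is stable under local perturbations. A quantitative form of this stability
then lets us replace all many-body terms by an on-site repulsion.
\end{abstract}

\parindent=0.0in
\parskip=0.05in

\section{Introduction}

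We construct gapped phases of the Hubbard model whose Hall conductance is a prescribed fraction.
The Hamiltonians describe electrons on the square lattice and have the form
\begin{equation}\label{eq:hubbard}
H=\sum_{x\sim y}\sum_{s=\up,\dn}t_{xy}\,c^*_{xs}c_{ys}+\sum_x v_x(n_{x\up}+n_{x\dn})
-\beta\sum_x(n_{x\up}-n_{x\dn})+U\sum_x n_{x\up}n_{x\dn}.
\end{equation}
Here $x\sim y$ are nearest neighbours, the amplitudes $t_{xy}=\overline{t_{yx}}$ and the real
potential $v$ are periodic, $\beta\in\R$ and $U>0$. The main tool is a form inequality which
implies stability of the gap and survives the elimination of high-energy modes.

For independent electrons the Hall conductance is an index \cite{BES}. An insulator determines a
class in van Daele $K$-theory \cite{Ke}. The Cayley transform of Bourne, Kellendonk and Rennie
\cite{BKR} turns this class into a Kasparov cycle, whose product with the Dirac class is an
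integer. The fractional quantum Hall effect lies outside the range of this pairing.

For interacting electrons on a torus, $D$ locally indistinguishable ground states below a spectral
gap have conductance in $D^{-1}\Z$ \cite{AS,BBDF1,BBDF2,HM,NTW}; see \cite{FH} for infinite systems.
These results assume the gap. A gap has been proved for weak interactions \cite{DS,Ha}, where the
conductance remains an integer \cite{GMP}, and for a truncated one-dimensional version of
Haldane's pseudopotential \cite{NWY}. Commuting projector models have zero conductance \cite{KF}
unless their sites are infinite-dimensional \cite{DW}. For lattice electrons with two-body
interactions the evidence for fractional phases has been numerical, see for example \cite{RB}.
In October 2026, Bachmann, Du and Fraas \cite{BDF} pointed to the lack of any microscopic model
with a provably fractional Hall conductance.

{\em For every rational number there is an open set of Hubbard models \eqref{eq:hubbard} which are
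gapped, uniformly in the volume, and have this number as their Hall conductance.}

The precise statement is Theorem \ref{thm:main}. It includes the topological degeneracy of the
ground state, and stability under weak disorder and weak additional interactions. The coefficients
$t$ and $v$ are designed for the purpose and have a large period. We prove nothing about uniform
hopping or about the Coulomb gas in a Landau level.

The closest precursor is the work of Levin, Burnell, Koch-Janusz and Stern \cite{LBKS}. They
obtained exactly soluble models by binding electrons to the fractional charges of a boson system
and putting the composites into a topological band structure. The model of Section
\ref{sec:gauge} is a finite-dimensional, purely electronic version of their idea, and like
Kitaev's model \cite{Ki} it is soluble because its gauge field is static. Such models have finely
tuned many-body terms. We have to show that they lie inside a phase, and that an on-site repulsion
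can reach this phase.

The stability theorems of \cite{BH,MZ} require a frustration-free Hamiltonian, and those of
\cite{DS,Ha} a quadratic one. We follow the scheme common to these papers, but isolate a hypothesis,
called rigidity, which can be checked for a gauged insulator. The reduction to \eqref{eq:hubbard}
uses perturbative gadgets \cite{KKR,OT}, which were applied to the Hubbard model in \cite{SV}, and
the local Schrieffer--Wolff transformation \cite{BDL,DFFR}. With couplings independent of the
volume, a gadget makes an error proportional to the volume \cite{BDLT}, which by itself says
nothing about a gap. We show that gadgets preserve rigidity, and so can be iterated.

Section \ref{sec:prelim} fixes notation. In Section \ref{sec:rigid} we define rigid Hamiltonians
and prove their stability. Section \ref{sec:gauge} produces a rigid Hamiltonian with any given
rational conductance. Section \ref{sec:elim} treats the elimination of modes, and Section
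\ref{sec:hubbard} applies it to the Hubbard model.

\section{Preliminaries}\label{sec:prelim}

{\bf Conventions}: We work on the torus $\Lambda=(\Z/L\Z)^2$ with the maximum distance $|x-y|$ and
balls $B_r(x)$. All objects depend on $L$, all statements are for large $L$, and constants do not
depend on $L$. We write $O(L^{-\infty})$ for a quantity which is $O(L^{-n})$ for every $n$.

Each site carries the same finite number of fermionic modes of charge one, and $Q_x$ is the number
of electrons at $x$. Operators act on the full Fock space. An \emph{observable} is an even operator,
and $\A_X$ is the algebra of observables built from the modes in $X$. An observable is
\emph{neutral} if it commutes with $\sum_xQ_x$. A \emph{Hamiltonian} of range $R$ and strength $J$
is a sum $H=\sum_xh_x$ of neutral self-adjoint terms $h_x\in\A_{B_R(x)}$ with $\|h_x\|\le J$.
A \emph{circuit} is a product of boundedly many layers, each a product of even unitaries (gates)
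with disjoint supports of bounded diameter. It is neutral if its gates are.

\subsection{Locality estimates}

For an observable $a$ we set
$$
\|a\|_{x,k}=\|a\|+\sup_{r\ge0}\,(1+r)^k\dist(a,\A_{B_r(x)}).
$$
An \emph{interaction} is a family $w=(w_x)_{x\in\Lambda}$ of self-adjoint observables. We write
$\|w\|_k=\max_x\|w_x\|_{x,k}$ and use the capital letter $W$ for $\sum_xw_x$.

\begin{lemma}\label{lem:LR}
For every $k$ there is $k'\ge k$ such that the following hold for all observables $a$.
\begin{enumerate}
\item For every interaction $z$, $\|[Z,a]\|_{x,k}\le C\|z\|_{k'}\|a\|_{x,k'}$.
\item If $H$ has range $R$ and strength $J$, then
$\|e^{itH}ae^{-itH}\|_{x,k}\le C(1+J|t|)^k\|a\|_{x,k}$ with $C=C(k,R)$.
\item Let $z(s)$, $s\in[0,1]$, be a continuous path of interactions and let
$\partial_s\cU_s=iZ(s)\cU_s$, $\cU_0=1$. Then $\|\cU_s^*a\,\cU_s\|_{x,k}\le C\|a\|_{x,k'}$, where
$C$ depends on $k$ and an upper bound for $\|z(s)\|_{k'}$.
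\end{enumerate}
\end{lemma}

These estimates are standard. One writes each observable as the telescoping sum of its best
approximations in the balls $B_r(x)$. The first estimate is then immediate. The others are the
fermionic Lieb--Robinson bounds of \cite{NSY}, with exponential and polynomial weights respectively.

We also use quasi-adiabatic continuation \cite{BMNS,HW}. Fix an even real Schwartz function $f$
with $\int f=1$ whose Fourier transform is supported in $(-1,1)$, and put
$\tilde f(t)=\frac12\sgn t-\int_0^tf$. Both functions decay rapidly. For $\gamma>0$ let
$$
\cF_H(a)=\int\gamma f(\gamma t)\,e^{itH}ae^{-itH}\,dt,\qquad
\cG_H(a)=\int\tilde f(\gamma t)\,e^{itH}ae^{-itH}\,dt .
$$
Let $P$ be the spectral projection for a part of the spectrum at distance at least $\gamma$ from
the rest. Taking matrix elements between eigenvectors gives
\begin{equation}\label{eq:filter}
\cF_H(H)=H,\qquad[\cF_H(a),P]=0,\qquad\partial P=i[\cG_H(\partial H),P],
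\end{equation}
where $\partial$ is the derivative along a smooth path of Hamiltonians.

\subsection{The Hall conductance}

The Hamiltonian $H$ in a constant vector potential $\theta\in\R^2$ is
$$
H(\theta)=\sum_xe^{i\theta\cdot X_x}h_xe^{-i\theta\cdot X_x},\qquad X_x=\sum_{y\in B_R(x)}(y-x)Q_y .
$$
This multiplies each neutral monomial by a phase, so it does not depend on the choice of the local
terms $h_x$. Suppose the $D$ lowest eigenvalues of $H(\theta)$ are separated from the others, and
let $P=P(\theta)$ be their spectral projection. The Kubo formula for the Hall conductance, in units
of $e^2/h$, is $\sH(H)=\sH(H,0)$, where
\begin{equation}\label{eq:kubo}
\sH(H,\theta)=\frac{2\pi i}{DL^2}\Tr\big(P[\partial_1P,\partial_2P]\big),\qquad
\partial_j=\partial/\partial\theta_j .
\end{equation}
Increasing $\theta_j$ by $2\pi/L$ conjugates $H(\theta)$ by $\exp(2\pi i\sum_yy_jQ_y/L)$. So if the
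gap is open for all $\theta$, the projections $P(\theta)$ define a vector bundle on
$\R^2/\frac{2\pi}L\Z^2$. Its Chern number $\Ch(H)\in\Z$ is $D$ times the mean of $\sH(H,\theta)$.

\begin{example}\label{ex:free}
By an \emph{insulator} we mean an invertible self-adjoint operator $h$ on $\ell^2(\Z^2,\C^n)$ which
is translation invariant and has nearest-neighbour hopping. Let $p(k)$ be the negative spectral
projection of its Bloch matrix. The index of its $K$-theory class is
$$
\ch(h)=\frac i{2\pi}\int_{[0,2\pi]^2}\tr\big(p[\partial_1p,\partial_2p]\big)\,dk\in\Z .
$$
For the second quantisation $d\Gamma(h)$ on $\Lambda$, the expression \eqref{eq:kubo} with $D=1$ is
a Riemann sum for this integral. It therefore equals $\ch(h)+O(1/L)$, uniformly in $\theta$. Every
integer occurs as $\ch(h)$: use direct sums of
$\sin k_1\,\sigma_1\pm\sin k_2\,\sigma_2+(1-\cos k_1-\cos k_2)\sigma_3$, where $\sigma_j$ are the
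Pauli matrices. \hfill$\diamond$
\end{example}

\section{Rigid Hamiltonians}\label{sec:rigid}

Let $E=E_1\le E_2\le\cdots$ be the eigenvalues of $H$, let $P$ be the spectral projection for the
first $D$ of them, and put $\omega(a)=D^{-1}\Tr(Pa)$. An interaction $w$ is \emph{null} if $w_xP=0$
for all $x$.

\begin{defn}
The Hamiltonian $H$ is \emph{rigid}, with degeneracy $D$ and exponent $k$, if
\begin{enumerate}
\item[(R1)] $E_{D+1}-E_D\ge\gamma$ for some $\gamma>0$;
\item[(R2)] for every $n$ there are $m$ and $C$ with $\|PaP-\omega(a)P\|\le CL^{-n}\|a\|_{x,m}$ for
all observables $a$ and all $x$;
\item[(R3)] there is $C$ such that $W\le C\|w\|_k(H-E)$ for every null interaction $w$.
\end{enumerate}
\end{defn}

Condition (R2), applied to the terms of $H$, gives $E_D-E=O(L^{-\infty})$. Given (R1), it suffices
to prove (R3) with $H-E+1$ on the right, because $W=(1-P)W(1-P)$. The three conditions make no
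reference to the charge, and they are preserved by conjugation with any circuit.

\subsection{Stability}

It will be important that the stability radius is polynomial in the energy scales, with a degree
that does not depend on the range.

\begin{thm}\label{thm:stable}
For every $k$ there are $n=n(k)$ and $k_1=k_1(k)$ with the following property. Let $H$ be rigid
with exponent $k$ and range $R$. Let $J\ge1$ bound its strength, $1/\gamma$ and the constant in
{\rm(R3)}. Then $H+V$ is rigid, with the same degeneracy and exponent $k_1$, for every Hamiltonian
$V$ of range $R$ and strength at most $\varepsilon J^{-n}$. Here $\varepsilon>0$ depends only on
$k$, $R$ and the number of modes per site. The constants for $H+V$, and the lower bound on $L$, are
uniform in $V$.
\end{thm}

\begin{proof}
Let $V=\sum_xv_x$ have strength $\delta\le1$, put $H_s=H+sV$, and assume $\gamma\le1$. Fix $L$ and
suppose that the gap above the $D$-th eigenvalue is at least $\gamma/2$ on the interval $[0,s]$.
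We use \eqref{eq:filter} with parameter $\gamma/2$. Then $P_s=\cU_sP\,\cU_s^*$, where $\cU_s$ is
generated by $z_x(s)=\cG_{H_s}(v_x)$. Put
$$
y_x=\cF_{H_s}(h_x+sv_x),\qquad u_x=\cU_s^*y_x\,\cU_s-\cF_H(h_x).
$$
Each $u_x$ commutes with $P$, and $\cU_s^*H_s\,\cU_s=H+\sum_xu_x$.

Lemma \ref{lem:LR}(2) gives $\|z(s)\|_m\le C_m\delta J^{2m+1}$ and $\|y\|_m\le C_mJ^{2m+1}$ for all
$m$. The second bound also holds for $\cF_H(h_x)$. Take $\delta$ so small that $\|z\|_{(2k)'}\le1$.
Then Lemma \ref{lem:LR}(3) gives $\|u\|_{2k}\le CJ^{n_1}$ with $n_1=n_1(k)$. All other norms of $u$
are bounded uniformly in $L$. Next,
\begin{gather*}
\|\cU_s^*y_x\,\cU_s-y_x\|\le\sup_{s'\le s}\|[Z(s'),y_x]\|,\\
\|e^{itH_s}h_xe^{-itH_s}-e^{itH}h_xe^{-itH}\|\le\int_{|t'|\le|t|}\|[V,e^{it'H}h_xe^{-it'H}]\|\,dt' .
\end{gather*}
After enlarging $n_1$, parts (1) and (2) of the lemma give $\|u_x\|\le C\delta J^{n_1}$. Since
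$\|a\|_{x,k}\le2\|a\|^{1/2}\|a\|_{x,2k}^{1/2}$, we obtain $\|u\|_k\le C\delta^{1/2}J^{n_1}$.

The interaction $w_x=(u_x-\omega(u_x))(1-P)$ is null. By (R2) it differs from $u_x-\omega(u_x)$ by
$O(L^{-\infty})$ in operator norm, and hence also in $\|\cdot\|_{x,k}$, as $\Lambda$ has diameter
less than $L$. If $\delta\le\varepsilon J^{-n}$ for suitable $\varepsilon$ and $n$, then (R3) gives
\begin{equation}\label{eq:relative}
\cU_s^*H_s\,\cU_s=H+W+\text{constant}+O(L^{-\infty}),\qquad WP=0,\qquad\pm W\le\tfrac18(H-E).
\end{equation}
Thus the gap of $H_s$ is at least $3\gamma/4$, once $L$ exceeds a bound independent of $s$ and $V$.
By continuity of the eigenvalues this holds up to $s=1$, which is (R1).

Condition (R2) for $P_1$ follows from Lemma \ref{lem:LR}(3). If $w'$ is null for $P_1$, then
$(\cU_1^*w'_x\,\cU_1)_x$ is null for $P$. So $\cU_1^*W'\cU_1\le C\|w'\|_{k'}(H-E)$, and
\eqref{eq:relative} gives (R3) with $k_1=k'$.
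\end{proof}

The next result is a variant of the constancy of the adiabatic curvature \cite{BBDF1,HM}.

\begin{prop}\label{prop:hall}
If $H$ is rigid, then $\Ch(H)$ is defined and $\sH(H)=\Ch(H)/D+O(1/L)$. The number $\Ch(H)$ is
unchanged by the perturbations of Theorem \ref{thm:stable} and by conjugation with a neutral circuit.
\end{prop}

\begin{proof}
For $\theta\in[0,2\pi/L]^2$ the difference $H(\theta)-H$ has strength $O(1/L)$. By Theorem
\ref{thm:stable} the gap is bounded below uniformly in $\theta$. With
$Z_j=\cG_{H(\theta)}(\partial_jH(\theta))$, Equation \eqref{eq:filter} gives
$\Tr(P[\partial_1P,\partial_2P])=\Tr(P[Z_1,Z_2])$. The derivative of this in $\theta_l$ is
$$
\Tr\Big(P\big(-i[Z_l,[Z_1,Z_2]]+[\partial_lZ_1,Z_2]+[Z_1,\partial_lZ_2]\big)\Big).
$$
By Duhamel's formula and Lemma \ref{lem:LR}, $Z_j$ and $\partial_lZ_j$ are sums of interactions
with all norms bounded. So the derivative is $O(L^2)$, and $\sH(H,\theta)$ differs from its mean
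by $O(1/L)$.

The path $H+sV$ is uniformly rigid and has bounded range. So is the path obtained by deforming the
gates of a neutral circuit to $1$. Along either path the gap is open for all $\theta$, and the
Chern number is constant.
\end{proof}

We say that two rigid Hamiltonians, possibly with different sets of modes, have the \emph{same
type} if they have the same $D$ and, for large $L$, the same $\Ch$.

\subsection{Local constraints}

Let $\pi_y$, $y\in\Lambda$, be commuting even projections supported within bounded distance of $y$.
We write $\cN=\sum_y(1-\pi_y)$ and, when a site $x$ is understood, $\Pi_r=\prod_{y\in B_r(x)}\pi_y$.
Note that
\begin{equation}\label{eq:count}
\sum_x\sum_{r\ge0}(1+r)^{-4}(1-\Pi_r)\le C\cN .
\end{equation}

\begin{lemma}\label{lem:pinch}
Suppose $P\le\pi_y$ for all $y$, and let $w$ be null with $\|w\|_{k+4}\le1$. Then there is a null
interaction $w'$ with $\|w'\|_k\le C$, whose terms commute with all $\pi_y$, such that
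$W\le W'+C\cN$.
\end{lemma}

\begin{proof}
The maps $a\mapsto\pi_ya\pi_y+(1-\pi_y)a(1-\pi_y)$ are commuting contractions which preserve the
condition $aP=0$. Any product of them enlarges supports by a bounded distance. Fix $x$. For
$r\ge-1$ let $w^{(r)}$ be the result of applying them to $w_x$ for all $y\notin B_r(x)$, and put
$u_r=w^{(r)}-w^{(r-1)}$. Then $w_x=w^{(-1)}+\sum_{r\ge0}u_r$.

Approximating $w_x$ in a ball slightly smaller than $B_r(x)$ gives
$\|u_r\|\le\rho_r:=C(1+r)^{-k-4}$. Together with $\|u_r\|_{x,k+4}\le C$, this gives
$\|u_r\|_{x,k}\le C(1+r)^{-4}$. Since $\Pi_ru_r\Pi_r=0$, the Cauchy--Schwarz inequality yields
$$
u_r\le2\rho_r(1-\Pi_r)+\rho_r^{-1}\Pi_ru_r^2\Pi_r .
$$
The last term annihilates $P$, commutes with every $\pi_y$, and has $\|\cdot\|_{x,k}$-norm at most
$C(1+r)^{-4}$. Put $w'_x=w^{(-1)}+\sum_r\rho_r^{-1}\Pi_ru_r^2\Pi_r$ and use \eqref{eq:count}.
\end{proof}

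\section{Dividing the index of an insulator}\label{sec:gauge}

Fix an insulator $h$ with $n_0$ negative bands and no spectrum in $(-\gamma_0,\gamma_0)$, and an
integer $q\ge2$. Put $N=q$ if $q$ is odd and $N=2q$ if $q$ is even. Then $\kappa=N-N/q$ is a
positive even integer. We construct a rigid Hamiltonian with degeneracy $N^2$ and conductance
$\ch(h)/q^2$.

\subsection{Free fermions}

Let $\omega_*$ be the ground state of $d\Gamma(h)$ on $\Lambda$. Choose a smooth
$f_+:\R\to[0,1]$ which vanishes on $(-\infty,\gamma_0/2]$ and equals $1$ on $[\gamma_0,\infty)$, and
let $f_-(t)=f_+(-t)$. The density of excitations at $y$ is
\begin{equation}\label{eq:nu}
\nu_y=\sum_\xi\Big(c^*(f_+(h)\xi)\,c(f_+(h)\xi)+c(f_-(h)\xi)\,c^*(f_-(h)\xi)\Big),
\end{equation}
where $\xi$ runs over the standard basis vectors at $y$.

\begin{lemma}\label{lem:free}
Let $k\ge8$ and let $b$ be a self-adjoint observable with $\|b\|_{x,k'}\le1$. For every state
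$\varphi$ and every $r$,
\begin{align}
|\varphi(b)-\omega_*(b)|&\le C(1+r)^{-k}+C\Big(\sum_{y\in B_r(x)}\varphi(\nu_y)\Big)^{1/2},
\label{eq:free1}\\
\varphi(b)&\le C\sum_y(1+|x-y|)^{-6}\varphi(\nu_y)+C\,\omega_*(b^2)^{1/4}.\label{eq:free2}
\end{align}
\end{lemma}

\begin{proof}
We add a second copy of the modes carrying the opposite $K$-theory class, as in \cite{Ha}. The
self-adjoint unitaries $S=\sgn(h)\otimes\sigma_3$ and $e=1\otimes\sigma_1$ anticommute. Hence the
rotation $O=\exp(\frac\pi4Se)=(1+Se)/\sqrt2$, familiar from van Daele $K$-theory
\cite[Section 2.1]{BKR}, satisfies $OeO^*=S$. The matrix elements of $Se$ decay rapidly, so Lemma
\ref{lem:LR}(3) applies to the automorphism $\alpha:c(\xi)\mapsto c(O\xi)$ and to its inverse.

Let $\omega'$ be the ground state of $d\Gamma(-h)$. Then $\omega_e=(\omega_*\otimes\omega')\circ\alpha$
is the ground state of $d\Gamma(e)$, which is a product state. Let $m_y$ count its excitations at $y$.
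We may assume that $\varphi$ is even, and we put $\tilde\varphi=(\varphi\otimes\omega')\circ\alpha$.
The unitary $O$ maps $(\xi,\pm\xi)/\sqrt2$ to $(f_\pm(h)\xi,\pm f_\mp(h)\xi)$, so
$\tilde\varphi(m_y)=\varphi(\nu_y)$.

Let $b_r$ be the partial expectation of $\alpha^{-1}(b)$ in $\omega_e$ over the sites outside
$B_r(x)$. Then $\|\alpha^{-1}(b)-b_r\|\le C(1+r)^{-k}$. Let $R_r$ be the projection onto the absence
of excitations in $B_r(x)$, so that $1-R_r\le\sum_{y\in B_r(x)}m_y$. Since
$R_rb_rR_r=\omega_*(b)R_r$, we obtain \eqref{eq:free1}.

By the Kadison--Schwarz inequality, $\|b_rR_r\|^2=\omega_e(b_r^2)\le\omega_*(b^2)=:\eta^2$. Put
$u_r=b_r-b_{r-1}$, with $b_{-1}=0$. Then $\|u_r\|\le\rho_r:=C(1+r)^{-k}$ and
$\|u_rR_r\|\le\min(2\eta,\rho_r)$. Therefore
$$
u_r\le\rho_r(1-R_r)+2(2\eta\rho_r)^{1/2}.
$$
Summing over $r$ and applying $\tilde\varphi$ gives \eqref{eq:free2}.
\end{proof}

\subsection{Coupling to a finite gauge field}

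We call the modes of $h$ the \emph{matter} modes and write $n_y$ for their occupation number at $y$.
We add two further kinds of modes to each site.
\begin{itemize}
\item For each of the two edges $xy$ leaving $x$ in a positive direction, the site $x$ gets $N$
modes labelled $0,\dots,N-1$. The edge is \emph{valid} if exactly one of them is occupied. The
operator $\cE_{xy}$ is the label of the occupied mode on valid states, and is zero otherwise. We put
$\cE_{yx}=-\cE_{xy}$ and
$$
d_y=n_y-n_0-(\dv\cE)_y,\qquad(\dv\cE)_y=\sum_{x\sim y}\cE_{yx}.
$$
\item Let $m_0$ be an integer bounding $|\lfloor d_y/N\rfloor|$. Each site gets a \emph{register} of
$2\kappa m_0$ modes. For $|m|\le m_0$, let $|m\rangle$ be its state with the first $\kappa(m_0-m)$
modes occupied.
\end{itemize}
We only use even operators on each edge and each register, so these behave as ordinary tensor factors.

For a positively oriented edge, let $\hat u_{xy}$ increase $\cE_{xy}$ by $1$ modulo $N$ if the edge
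is valid and the registers at $x$ and $y$ are in the state $|0\rangle$. Let it be zero otherwise.
Put $\hat u_{yx}=\hat u_{xy}^*$ and $\hat u_{xx}=1$. These are commuting normal operators with
eigenvalues in $\mu_N\cup\{0\}$, where $\mu_N$ is the group of $N$-th roots of unity. For a
configuration $u$ of eigenvalues, let $h_u$ have kernel $u_{xy}h_{xy}$, and define $\nu_y(u)$ by
\eqref{eq:nu} with $h_u$ in place of $h$. A plaquette is \emph{flat} if the product of the
$u_{xy}$ around it is $1$.

A function $g:\Lambda\to\mu_N$ acts by the gauge transformation $G(g)=\prod_yg_y^{d_y}$. This sends
$u$ to $(g\cdot u)_{xy}=g_xu_{xy}g_y^{-1}$ and acts on the matter by
$\Gamma(g)=\prod_yg_y^{n_y-n_0}$. Let $\pi_y$ be the projection onto the states in which
$d_y\equiv0\bmod N$ and the plaquette with lower left corner $y$ is flat. The $\pi_y$ commute with
each other, with $d\Gamma(h_{\hat u})$ and with every $\nu_x(\hat u)$. We define
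$$
H_0=d\Gamma(h_{\hat u})+K\cN,\qquad\cN=\sum_y(1-\pi_y).
$$

We will use the following observation twice. A smooth function $F$ is approximated on a bounded
interval by polynomials of degree $r$ with error $O(r^{-\infty})$. Hence, for a basis vector $\xi$ at $y$,
\begin{equation}\label{eq:poly}
\|F(h_u)\xi-F(h_{u'})\xi\|=O(r^{-\infty})\quad\text{if }u=u'\text{ on }B_r(y).
\end{equation}

\begin{lemma}\label{lem:spectrum}
If $K$ is large enough, then $H_0$ satisfies {\rm(R1)} with $D=N^2$. Moreover $\cN P=0$,
$\nu_y(\hat u)P=0$, and
\begin{equation}\label{eq:coercive}
H_0-E\ge\cN+\frac{\gamma_0}2\sum_y\nu_y(\hat u)-O(L^{-\infty}).
\end{equation}
The same $K$ works for all the insulators $h(\theta)$ with kernel $e^{i\theta\cdot(x-y)}h_{xy}$.
\end{lemma}

\begin{proof}
Choose a smooth $F$ with $F(t)\le\min(t,0)$, and with equality for $|t|\ge\gamma_0$. In an
eigenbasis of $h_u$ we see that
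$$
d\Gamma(h_u)\ge\Tr F(h_u)+\frac{\gamma_0}2\sum_y\nu_y(u).
$$
If all plaquettes in $B_r(y)$ are flat and $r\le L/4$, then $u=g\cdot1$ on $B_r(y)$ for some $g$.
By \eqref{eq:poly}, the diagonal entries of $F(h_u)$ and $F(h)$ at $y$ then differ by
$O(r^{-\infty})$. Summing over $y$ gives
$$
|\Tr F(h_{\hat u})-\Tr F(h)|\le C\cN+O(L^{-\infty}).
$$
With $K=C+1$ this is \eqref{eq:coercive}, with $\Tr F(h)$ in place of $E$.

The flat configurations form $N^2$ gauge orbits, labelled by their holonomies, and the stabiliser
of each consists of the constant $g$. So $\ker\cN$ is a sum of $N^2$ copies of the space of matter
states with particle number $n_0L^2$ modulo $N$. On each copy $H_0$ acts as $d\Gamma(h_u)$, and a
$U(1)$ gauge transformation turns $h_u$ into $h(\theta_u)$ for some $\theta_u$. Each copy therefore
has a unique ground state. It has $n_0L^2$ particles, energy $\Tr F(h)+O(L^{-\infty})$ and a gap of
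at least $\gamma_0$ above it. All constants depend only on $\gamma_0$, the number of bands and the
norms $\|h_{xy}\|$, so they are the same for $h(\theta)$.
\end{proof}

We next fix the gauge locally. Let $3\le r\le L/4$, $B=B_r(x)$, and let $\psi$ be a unit vector in
the range of $\Pi_r$. Write $\psi=\sum_u|u\rangle\otimes\psi(u)$, where $u$ runs over the flat
configurations on the edges with both ends in $B$. Choose $g_u:B\to\mu_N$ with $u=g_u\cdot1$, and
define a state of the matter modes by
$$
\varphi_\psi(b)=\sum_u\big\langle\psi(u),\Gamma(g_u)b\,\Gamma(g_u)^*\psi(u)\big\rangle .
$$
Since $\Gamma(g)\nu_y\Gamma(g)^*=\nu_y(g\cdot1)$, Equation \eqref{eq:poly} gives
\begin{equation}\label{eq:nu-compare}
\varphi_\psi(\nu_y)=\langle\psi,\nu_y(\hat u)\psi\rangle+O(r^{-\infty}),\qquad|x-y|\le r/2 .
\end{equation}

\begin{lemma}\label{lem:flat}
There is a unital completely positive map $a\mapsto a^\flat$ from $\A_{B_{L/4-2}(x)}$ to the matter
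observables with the following properties. If $a\in\A_{B_t(x)}$, then $a^\flat\in\A_{B_{t+1}(x)}$, and
$\langle\psi,a\psi\rangle=\varphi_\psi(a^\flat)$ for all $\psi$ as above with $r\ge t+2$.
\end{lemma}

\begin{proof}
Compress $a$ to the states in which the edges and registers at the sites of $B_t(x)$ are valid and
equal to $|0\rangle$ respectively. Then average it over all gauge transformations. Neither step
changes $\langle\psi,a\psi\rangle$ or enlarges the support. The matrix elements $a(u,u')$ of the
result are matter observables, and
$$
a(g\cdot u,g\cdot u')=\Gamma(g)a(u,u')\Gamma(g)^*.
$$
Suppose $u$ and $u'$ are flat on $B$ and $a(u,u')\ne0$. Then they agree outside $B_{t+1}(x)$. As
$B\setminus B_{t+1}(x)$ is connected, $u'=g\cdot u$ for a unique $g$ equal to $1$ outside
$B_{t+1}(x)$. Since $G(g)\psi=\psi$, we have $\psi(u')=\Gamma(g)\psi(u)$. Hence
$\langle\psi,a\psi\rangle=\varphi_\psi(a^\flat)$, where
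$$
a^\flat=\sum_ga(1,g\cdot1)\Gamma(g)
$$
and the sum is over such $g$. This expression does not depend on $t$ or $r$, and it commutes with
constant gauge transformations.

Let $|\mathbf 1\rangle$ be the state with all $u_{xy}=1$. The map
$\iota\phi=N^{-|B|/2}\sum_{g\in\mu_N^B}G(g)(|\mathbf 1\rangle\otimes\phi)$ is an isometry from the
matter Fock space into the range of $\Pi_r$. Taking $\psi=\iota\phi$ shows that
$a^\flat=\iota^*a\iota$, which is unital and completely positive in $a$.
\end{proof}

\begin{prop}\label{prop:H0}
The Hamiltonian $H_0$ is rigid.
\end{prop}

\begin{proof}
Put $r_0=\lfloor L/4\rfloor$ and let $k\ge8$. Given a self-adjoint $a$ with $\|a\|_{x,k'}\le1$, let
$a_0$ be a best self-adjoint approximation in $\A_{B_{r_0-2}(x)}$ and put $b=a_0^\flat$. Lemma
\ref{lem:flat} gives $\|b\|_{x,k'}\le C$. Approximating $a$ in $B_{r-2}(x)$, it also gives
\begin{equation}\label{eq:transfer}
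|\langle\psi,a\psi\rangle-\varphi_\psi(b)|\le Cr^{-k}
\end{equation}
for unit vectors $\psi$ in the range of $\Pi_r$, where $3\le r\le r_0$.

If $\psi$ is in the range of $P$, we take $r=r_0$. By \eqref{eq:nu-compare},
$\varphi_\psi(\nu_y)=O(L^{-\infty})$ on $B_{r_0/2}(x)$. So \eqref{eq:free1} gives
$|\langle\psi,a\psi\rangle-\omega_*(b)|\le CL^{-k}$. As $k$ is arbitrary, this is (R2).

For (R3) take $k=8$. By Lemma \ref{lem:pinch} and \eqref{eq:coercive}, it is enough to treat a null
interaction $w$ with $\|w\|_{k'}\le1$ whose terms commute with all $\pi_y$. Let $a=w_x$, and let
$\psi_0$ be the ground state with trivial holonomy. Since $a\psi_0=0$,
$$
\omega_*(b^2)\le\omega_*\big((a_0^2)^\flat\big)=\|a_0\psi_0\|^2\le CL^{-16}.
$$
Now \eqref{eq:transfer}, \eqref{eq:free2} and \eqref{eq:nu-compare} show that, on the range of $\Pi_r$,
$$
w_x\le C\sum_y(1+|x-y|)^{-6}\nu_y(\hat u)+Cr^{-4}.
$$
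Both sides commute with the decreasing projections $\Pi_r$. So on the whole Fock space
$$
w_x\le C\sum_y(1+|x-y|)^{-6}\nu_y(\hat u)+C\sum_{r\ge0}(1+r)^{-4}(1-\Pi_r)+CL^{-4}.
$$
Summing over $x$ and using \eqref{eq:count} and \eqref{eq:coercive} gives $W\le C(H_0-E+1)$.
\end{proof}

\subsection{Fractional charge}

So far the registers have been spectators. We now use them to screen all but a fraction $1/q$ of
the charge of each matter particle. Let $\cC$ be the circuit whose gate at $y$ exchanges the
register states $|0\rangle$ and $|\lfloor d_y/N\rfloor\rangle$ and fixes the other occupation
states. The gates commute. They are even because $\kappa$ is even, but they are not neutral.

\begin{thm}\label{thm:divide}
The operator $H_1=\cC H_0\cC^*$ is a translation invariant rigid Hamiltonian with degeneracy
$D=N^2$ and $\Ch(H_1)/D=\ch(h)/q^2$.
\end{thm}

\begin{proof}
Consider a matrix element of a local term of $H_0$ in the occupation basis, and write $\Delta$ for
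the change of a quantity across it. Each $\Delta d_y$ is a multiple of $N$, and vanishes unless
the register at $y$ is in the state $|0\rangle$. Across the corresponding matrix element of $H_1$
we therefore have
\begin{equation}\label{eq:charge}
\Delta Q_y=\Delta n_y-\frac\kappa N\Delta d_y=\frac1q\Delta n_y+\frac\kappa N\Delta(\dv\cE)_y .
\end{equation}
The sum over $y$ vanishes, so the terms of $H_1$ are neutral. Thus $H_1$ is a Hamiltonian, and it is
rigid by Proposition \ref{prop:H0}.

Let $H_0^\theta$ be $H_0$ with $h(\theta)$ in place of $h$. Summation by parts in \eqref{eq:charge} gives
$$
H_1(\theta)=\cC\,V_\theta H_0^{\theta/q}V_\theta^*\,\cC^*,\qquad
V_\theta=\exp\Big(-\frac{i\kappa}N\sum_{xy}\theta\cdot(y-x)\,\cE_{xy}\Big),
$$
where the sum is over positively oriented edges. For a local orthonormal frame $\psi_m(\theta)$ of
a ground space, $\Tr(P[\partial_1P,\partial_2P])$ is the curl of
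$\sum_m\langle\psi_m,\nabla\psi_m\rangle$. Replacing $\psi_m$ by $V_\theta\psi_m$ adds to this
vector a linear combination of the expectations of the $\cE_{xy}$. A ground state of
$H_0^{\theta/q}$ is fixed by the product of the $\hat u$ around any plaquette, which shifts the
labels of its edges cyclically. So these expectations all equal $(N-1)/2$, and $V_\theta$ does not
change the curl.

By the proof of Lemma \ref{lem:spectrum}, the ground states of $H_0^{\theta/q}$ are those of
$d\Gamma(h(\theta_u+\theta/q))$, one in each of $N^2$ orthogonal subspaces which do not depend on
$\theta$. Example \ref{ex:free} and the chain rule give $\sH(H_1)=\ch(h)/q^2+O(1/L)$. Both
$\Ch(H_1)$ and $D\ch(h)/q^2$ are integers, so they are equal by Proposition \ref{prop:hall}.
\end{proof}

\section{Eliminating high-energy modes}\label{sec:elim}

We add finitely many \emph{new} modes to every site and declare each to be empty or filled in a
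reference state. Let $\Pi_X$ project onto the reference state of the new modes in $X$, and put
$\Pi=\Pi_\Lambda$. Write $\langle a\rangle$ for the partial expectation of $a$ in the reference
state. It is an observable of the old modes, and $\|\langle a\rangle\|_{x,k}\le\|a\|_{x,k}$. Let
$$
M=\sum_{i\ \rm empty}\mu_in_i+\sum_{i\ \rm filled}\mu_i(1-n_i),
$$
with weights $\mu_i\in\{1,2\}$, equal to $1$ unless stated otherwise. Let $M_X$ be the part of this
sum over the modes in $X$. Inverses of $M$ and $M_X$ are taken on the complements of their kernels.

\begin{lemma}\label{lem:frozen}
Let $H$ be a rigid Hamiltonian of the old modes, with exponent $k\ge4$. Let $Y$ be a Hamiltonian with
$Y\Pi=0$ and $Y\ge M$. Then $H+Y$ is rigid, with ground state projection $P\Pi$ and exponent $k+4$.
The constants in {\rm(R1)--(R3)} do not depend on $Y$.
\end{lemma}

\begin{proof}
On the range of $\Pi$ we have $H+Y=H$, and on its complement $H+Y\ge E+1$. This gives (R1).
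Condition (R2) follows from $\Pi a\Pi=\langle a\rangle\Pi$.

For (R3) we apply Lemma \ref{lem:pinch} with $\pi_y=\Pi_{\{y\}}$, so that $\cN\le M$. We may then
assume that $w$ is null, $\|w\|_k\le1$, and $w_x$ commutes with all $\pi_y$. Approximating $w_x$ in
$B_r(x)$ shows that $\|(w_x-\langle w_x\rangle)\Pi_r\|\le2(1+r)^{-k}$, while
$(w_x-\langle w_x\rangle)\Pi=0$. So $W\le\langle W\rangle+CM$ by \eqref{eq:count}. The interaction
$(\langle w_x\rangle)_x$ is null for $P$. Hence $W\le C(H-E+M)\le C(H+Y-E)$.
\end{proof}

\begin{thm}\label{thm:gadget}
Let $H$ be a rigid Hamiltonian of the old modes. Let $T_0$ and $T_1$ be Hamiltonians of all the
modes such that
\begin{equation}\label{eq:effective}
\Pi T_1\Pi=0,\qquad\Pi T_0\Pi-\Pi T_1M^{-1}T_1\Pi=(H+\text{\rm constant})\,\Pi .
\end{equation}
Then there is $\lambda_0$, independent of $L$, such that for each $\lambda\ge\lambda_0$ the
Hamiltonian $H_\lambda=\lambda^2M+\lambda T_1+T_0$ is rigid and has the same type as $H$.
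\end{thm}

\begin{proof}
Let $k$ be the exponent of $H$. In the notation of Theorem \ref{thm:stable}, put
$k_2=\max(k_1(k),4)+4$ and $n=n(k_2)$.

A neutral self-adjoint $t\in\A_X$ decomposes as $t=\langle t\rangle+t'+t''$, where
$$
t'=(1-\Pi_X)(t-\langle t\rangle)(1-\Pi_X),\qquad t''=(1-\Pi_X)t\,\Pi_X+\Pi_Xt(1-\Pi_X).
$$
We have $t'\Pi=0$ and $\pm t'\le2\|t\|M_X$. The neutral skew-adjoint observable
$$
s=M_X^{-1}(1-\Pi_X)t\,\Pi_X-\Pi_Xt(1-\Pi_X)M_X^{-1}
$$
satisfies $[s,M]=-t''$.

Put $\tau=1/\lambda$ and consider $\tau^2H_\lambda=M+\tau T_1+\tau^2T_0$. For $j=1,\dots,2n+2$ in
turn, let $t_x$ be the local terms of the current coefficient of $\tau^j$, and conjugate by a circuit
with gates $\exp(\tau^js_x)$. The result has bounded range, and its local terms are analytic in
$\tau$ uniformly in $L$. Orders below $\tau^j$ are unchanged, and the terms $t_x''$ are removed.
We obtain a neutral circuit $\cC$ with
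\begin{equation}\label{eq:normal}
\cC H_\lambda\cC^*=\lambda^2M+\sum_{j=1}^{2n+2}\lambda^{2-j}(K_j+Y_j)+\lambda^{-2n-1}V_\lambda .
\end{equation}
Here $K_j$ acts on the old modes and $Y_j$ is a sum of terms of the form $t'$. All ranges and
strengths are bounded independently of $\lambda\ge1$.

The first condition in \eqref{eq:effective} gives $K_1=0$. To find $K_2$, write
$\cC=\exp(\tau S+\tau^2S'+\cdots)$ for fixed $L$. Then $S\Pi=M^{-1}T_1\Pi$ and $\Pi[S',M]\Pi=0$, so
$$
K_2\Pi=\Pi\big(T_0+[S,T_1]+\tfrac12[S,[S,M]]\big)\Pi=\Pi T_0\Pi-\Pi T_1M^{-1}T_1\Pi .
$$
Thus, up to a constant, \eqref{eq:normal} equals $H'+Y+\lambda^{-2n-1}V_\lambda$, where
$$
H'=H+\sum_{j\ge3}\lambda^{2-j}K_j,\qquad Y=\lambda^2M+\sum_{j\ge1}\lambda^{2-j}Y_j .
$$

For large $\lambda$, Theorem \ref{thm:stable} and Proposition \ref{prop:hall} show that $H'$ is
rigid, uniformly in $\lambda$, with the same type as $H$. Also $Y\Pi=0$ and
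$Y\ge(\lambda^2-C\lambda)M\ge M$. By Lemma \ref{lem:frozen}, $H'+Y$ is rigid with exponent $k_2$ and
with constants independent of $\lambda$. The same two properties hold for $Y(\theta)$. So the ground
state projection of $H'(\theta)+Y(\theta)$ is that of $H'(\theta)$ times $\Pi$, and the type is unchanged.

The strength of $H'+Y$ is at most $C\lambda^2$. By Theorem \ref{thm:stable} it tolerates
perturbations of the range of $V_\lambda$ and of strength $c\lambda^{-2n}$, with $c>0$ independent
of $\lambda$. For large $\lambda$ this covers $\lambda^{-2n-1}V_\lambda$. Conjugating back by $\cC$
completes the proof.
\end{proof}

\section{Application to the Hubbard model}\label{sec:hubbard}

In this section all Hamiltonians are translation invariant, and each construction is carried out
for all translates at once. To \emph{replace} a rigid Hamiltonian means to find another rigid
Hamiltonian of the same type. We use Theorem \ref{thm:gadget} finitely many times, fixing $\lambda$
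at each step before the next. For a one-particle vector $\chi$ we write $n(\chi)=c^*(\chi)c(\chi)$.

\subsection{Two-body interactions}

The degree of an operator is its degree as a polynomial in creation and annihilation operators.

\begin{lemma}\label{lem:quartic}
Every rigid Hamiltonian can be replaced by one of degree at most $4$.
\end{lemma}

\begin{proof}
Let $H$ have degree $2k\ge6$. Modulo degree $2k-2$, it is a sum of local terms $A^*B+B^*A$, where
$A$ and $B$ are monomials with $\lceil k/2\rceil$ annihilation and $\lfloor k/2\rfloor$ creation
operators. If $A$ involves $k$ distinct modes, let $A'$ be $A$ with one annihilation operator
replaced by its adjoint. Otherwise let $A'=0$. In both cases $A^*A+A'^*A'$ involves at most $k-1$
modes, so it has degree at most $2k-2$. Defining $B'$ in the same way, we see that
$$
A^*B+B^*A+(A-B)^*(A-B)+A'^*A'+B'^*B'
$$
has degree at most $2k-2$.

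So there are local operators $A_j$ of degree at most $k$ such that $T_0=H+\sum_jA_j^*A_j$ has degree
at most $2k-2$. Each $A_j$ changes the particle number by $-1$ or $1$ if $k$ is odd, and by $0$ or
$2$ if $k$ is even. Give each $j$ its own new modes. In these four cases let $\eta_j$ be, respectively,
$$
c_{\rm e}^*,\qquad c_{\rm f},\qquad\sqrt2\,c_{\rm e}^*c_{\rm f},\qquad\sqrt2\,c_{\rm f}c_{\rm f'},
$$
where the mode e is empty and the modes f, f$'$ are filled. Then
$T_1=\sum_j(\eta_jA_j+A_j^*\eta_j^*)$ is neutral and has degree at most $2k-2$. It satisfies
$\Pi T_1\Pi=0$ and $\Pi T_1M^{-1}T_1\Pi=\sum_jA_j^*A_j\Pi$. Theorem \ref{thm:gadget} therefore lowers
the degree, and we iterate.
\end{proof}

\begin{lemma}\label{lem:species}
Every rigid Hamiltonian can be replaced by one with one-particle space $\fh_1\oplus\fh_2$ and of the form
\begin{equation}\label{eq:species}
H=d\Gamma(t_1\oplus t_2)+\sum_jn(\chi_j)\,n(\phi_j),\qquad\chi_j\in\fh_1,\quad\phi_j\in\fh_2 .
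\end{equation}
Here $t_1$ and $t_2$ have finite range, and the $(\chi_j,\phi_j)$ are the translates of finitely many
pairs of finitely supported vectors.
\end{lemma}

\begin{proof}
We may assume that the degree is at most $4$. The normal-ordered quartic part of a local term is a
Hermitian form on the exterior square of a finite-dimensional space. By polarisation in each factor,
a Hermitian form which vanishes on all vectors $\chi\wedge\chi'$ is zero. So the projections onto
such vectors span the Hermitian forms. The quartic part of the Hamiltonian is therefore a sum of
terms $z\,n(\chi)n(\chi')$, with $z\in\R$ and $\chi,\chi'$ orthonormal.

Let $\fh_1$ consist of the old modes. For each such term add to $\fh_2$ a filled mode $\xi$ and an
empty mode $\xi'$. Put $\phi_\pm=(\xi\pm\xi')/\sqrt2$ and $s=-\sgn z$, and let $T_1$ be the sum of the terms
$$
|z|^{1/2}\Big(n(\chi)\big(2n(\phi_+)-1\big)+n(\chi')\big(2n(\phi_s)-1\big)\Big).
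$$
Since $(2n(\phi_\pm)-1)\Pi=\pm c^*(\xi')c(\xi)\Pi$, we have $\Pi T_1\Pi=0$. Each term contributes
$$
-\tfrac12|z|\big(n(\chi)+s\,n(\chi')\big)^2=z\,n(\chi)n(\chi')-\tfrac12|z|\big(n(\chi)+n(\chi')\big)
$$
to $-\Pi T_1M^{-1}T_1\Pi$. So \eqref{eq:effective} holds with $T_0$ quadratic in the old modes. The
quartic coefficients of $H_\lambda$ are positive and can be absorbed into the vectors. Up to a
constant, $H_\lambda$ has the form \eqref{eq:species}.
\end{proof}

\subsection{On-site repulsion and the square lattice}

A \emph{Hubbard model on a periodic graph} is a Hamiltonian of the form \eqref{eq:hubbard} in which
$x$ runs over the vertices of a $\Z^2$-periodic graph of bounded degree. Each site of $\Lambda$,
now called a cell, contains finitely many vertices.

\begin{lemma}\label{lem:onsite}
Every rigid Hamiltonian can be replaced by a Hubbard model on a periodic graph.
\end{lemma}

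\begin{proof}
Start from \eqref{eq:species}. Let $\fh_3$ have orthonormal basis $\xi_{j,\pm}$, and let $p_1,p_2,p_3$
be the projections onto the summands of $\fh=\fh_1\oplus\fh_2\oplus\fh_3$. Put
$$
X=\sum_{j,\pm}\Big(|\chi_j\pm\phi_j\rangle\langle\xi_{j,\pm}|-|\xi_{j,\pm}\rangle\langle\chi_j\pm\phi_j|\Big).
$$
Then $p_1Xp_2=0$, and the sum over both signs gives $p_1X^2p_2=0$. Write $X=X_1+\dots+X_m$, where
each $X_i$ is a translation invariant direct sum of skew-adjoint $2\times2$ blocks. For $\delta>0$
the unitary
$$
\Theta=e^{\delta X_1/2}\cdots e^{\delta X_m/2}\,e^{\delta X_m/2}\cdots e^{\delta X_1/2}
=1+\delta X+\tfrac12\delta^2X^2+O(\delta^3)
$$
is translation invariant, and its range is bounded independently of $\delta$.

We now add spin. In $\fh\otimes\C^2$ we take $\fh_1\otimes{\up}$ and $\fh_2\otimes{\dn}$ as the old
modes. Among the new modes, those of $\fh_2\otimes{\up}$ are filled and the rest are empty. Up to a constant,
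$$
d\Gamma\big(\tfrac12(p_1-p_2+3p_3)\otimes1-\tfrac12\otimes\sigma_3\big)
$$
is an operator $M$ as in Section \ref{sec:elim}, with weight $2$ on $\fh_3\otimes{\dn}$. Let $\xi$ run
over the standard basis of $\fh$, put $U=\frac12\delta^{-4}$ and $T_1=0$, and define
\begin{align*}
t_2'&=t_2-U\sum_\xi\|p_2\Theta\xi\|^2\,|p_2\Theta\xi\rangle\langle p_2\Theta\xi|,\\
T_0&=d\Gamma\big((t_1\oplus t_2'\oplus0)\otimes1\big)
+U\sum_\xi n(\Theta\xi\otimes{\up})\,n(\Theta\xi\otimes{\dn}).
\end{align*}
For $\zeta\in\fh$ we have
$\langle n(\zeta\otimes{\up})\,n(\zeta\otimes{\dn})\rangle=\big(n(p_1\zeta)+\|p_2\zeta\|^2\big)n(p_2\zeta)$.
Therefore, up to a constant,
$$
\langle T_0\rangle=d\Gamma(t_1\oplus t_2)+U\sum_\xi n(p_1\Theta\xi)\,n(p_2\Theta\xi).
$$
If $\xi$ lies in $\fh_1$ or $\fh_2$, one of the vectors $p_i\Theta\xi$ is $O(\delta^3)$, and the
corresponding term is $O(\delta^2)$. The vectors $\xi_{j,+}$ and $\xi_{j,-}$ together contribute
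$n(\chi_j)n(\phi_j)+O(\delta)$. So for small $\delta$, Theorem \ref{thm:stable} and Proposition
\ref{prop:hall} show that $\langle T_0\rangle$ is rigid with the same type as $H$.

Fix such a $\delta$ and apply Theorem \ref{thm:gadget} to $\lambda^2M+T_0$. The second quantisation
of $\Theta\otimes1$ is a neutral circuit. Conjugating by its inverse turns the interaction into
$U\sum_\xi n_{\xi\up}n_{\xi\dn}$. The quadratic part is then a spin-independent operator of finite
range, plus a Zeeman term with $\beta=\lambda^2/2$.
\end{proof}

The last reduction uses the subdivision, fork and crossing moves of Oliveira and Terhal \cite{OT},
applied to the hopping graph.

\begin{lemma}\label{lem:square}
A rigid Hubbard model on a periodic graph can be replaced by a Hubbard model \eqref{eq:hubbard} on
the square lattice, whose cells are $\ell\times\ell$ squares for some $\ell$.
\end{lemma}

\begin{proof}
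Choose vertices $x_1,\dots,x_m$ and numbers $\alpha_i\in\C$, and put $A_s=\sum_i\alpha_ic_{x_is}$.
Add an empty vertex $z$ and let $T_1=\sum_s(c_{zs}^*A_s+A_s^*c_{zs})$. Let $T_0$ be
$H+\sum_sA_s^*A_s$, together with the Zeeman and Hubbard terms at $z$. After summing over
translates, \eqref{eq:effective} holds. Thus we may join a new vertex to $x_1,\dots,x_m$, provided
we add $\overline{\alpha_i}\alpha_j$ to $t_{x_ix_j}$ and adjust the potential. Choosing the
$\alpha_i$ to cancel existing amplitudes gives three moves.
\begin{enumerate}
\item An edge $x_1x_2$ is replaced by $x_1z$ and $zx_2$.
\item Edges $x_1x_2$ and $x_1x_3$ are replaced by the three edges $zx_i$ and the edge $x_2x_3$.
\item Edges $x_1x_3$ and $x_2x_4$ are replaced by the four edges $zx_i$ and the cycle $x_1x_2x_3x_4$.
\end{enumerate}

Suppose a vertex $x_1$ has degree at least $4$. Subdivide every edge twice and apply the second move
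at $x_1$. This lowers the degree of $x_1$, and all new vertices have degree at most $3$. After
finitely many steps every vertex has degree at most $3$.

Draw the resulting graph periodically in the plane, with each vertex in its own cell and with edges
drawn as axis-parallel polygonal paths in general position. We may assume that the drawing lies on
the grid $\ell^{-1}\Z^2$. Increasing $\ell$, we may also assume that the $5\times5$ block of grid
points around each crossing meets only two straight segments and no vertex. Use the first move to
put a vertex at every grid point of every path, except at the crossings. Use the third move at each
crossing, with $z$ at the crossing point. This creates four diagonal edges, which we subdivide
through the four diagonal neighbours of $z$. Finally add an isolated empty vertex at each unused
grid point, which is the case $m=0$. Every edge now joins nearest neighbours.
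\end{proof}

\subsection{Fractional phases}

The preceding lemmas, applied to the Hamiltonian of Theorem \ref{thm:divide}, give the main result.

\begin{thm}\label{thm:main}
Let $U>0$, $p\in\Z$ and $q\ge2$. Put $D=q^2$ if $q$ is odd and $D=4q^2$ if $q$ is even. There are an
integer $\ell$, $\ell\Z^2$-periodic coefficients $t$ and $v$, and numbers $\beta$ and $\gamma>0$ such
that, for all large multiples $L$ of $\ell$, the Hubbard model \eqref{eq:hubbard} on $(\Z/L\Z)^2$ has
the following properties.
\begin{enumerate}
\item Its $D$ lowest eigenvalues on Fock space lie in an interval of length $O(L^{-\infty})$, at
distance at least $\gamma$ from the rest of the spectrum.
\item Their spectral projection satisfies $\|PaP-\omega(a)P\|=O(L^{-\infty})\|a\|$ for observables
$a$ with support of bounded diameter.
\item The Hall conductance is $\sH(H)=p/q+O(1/L)$, and its mean over $\theta$ is exactly $p/q$.
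\item For every $R$ there is $\varepsilon>0$ such that statements {\rm1--3} also hold for $H+V$,
when $V$ is any Hamiltonian of range $R$ and strength at most $\varepsilon$.
\end{enumerate}
\end{thm}

\begin{proof}
By Example \ref{ex:free} there is an insulator with $\ch(h)=pq$. Theorem \ref{thm:divide} gives a
translation invariant rigid Hamiltonian with degeneracy $D$ and $\Ch/D=p/q$. By Lemmas
\ref{lem:quartic}--\ref{lem:square} we can replace it by a Hubbard model on the square lattice.
Multiplying by a positive constant gives the required value of $U$.

We now regard the vertices, rather than the $\ell\times\ell$ cells, as sites. This changes the norms
$\|\cdot\|_{x,k}$ to equivalent ones, so it preserves rigidity. It changes $H(\theta)$ into
$e^{i\theta\cdot X}H(\ell\theta)e^{-i\theta\cdot X}$, where $X=\sum_yo_yQ_y$ and $o_y$ is the position
of $y$ within its cell. So it also preserves the Chern number. Statements 1 and 2 now follow from
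(R1) and (R2), statement 3 from Proposition \ref{prop:hall}, and statement 4 from Theorem
\ref{thm:stable} and Proposition \ref{prop:hall}.
\end{proof}

\begin{rmk}
The perturbation in statement 4 need not be periodic. It may be a weak disorder potential, a weak
interaction of longer range, or a small change of $t$, $v$, $\beta$ and $U$. In particular, the
conductance has a plateau at $p/q$ as the chemical potential varies. By statement 2 all $D$ ground
states have the same number of electrons, so $\gamma$ is also a gap for charged excitations.
\hfill$\diamond$
\end{rmk}

\begin{rmk}
By Proposition \ref{prop:hall}, the mean conductance of any rigid Hamiltonian is rational. So the
conductances of rigid Hubbard models form exactly the set $\mathbb{Q}$, whereas the index pairings
of free insulators give $\Z$. The degeneracy in Theorem \ref{thm:main} is not the smallest one
allowed by \cite{BBDF2}. For conductance $1/3$ it is $9$, while Laughlin's state has degeneracy $3$.
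Lemmas \ref{lem:quartic}--\ref{lem:square} apply to every translation invariant rigid Hamiltonian,
so any such Hamiltonian with the minimal degeneracy would give a Hubbard model with the same property.
\hfill$\diamond$
\end{rmk}

\end{document}
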